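\documentclass[11pt,a4paper]{article}
\usepackage{amssymb, amsmath}

\def\proof{\par\medskip\noindent {\sc Proof. }}
\def\intg{\mathbb Z}
\def\rat{\mathbb Q}
\def\rea{\mathbb R}
\def\com{\mathbb C}
\def\ra{\rightarrow}
\def\Ht{H^2_{\mathrm{tr}}}
\def\Muk{\widetilde{\Lambda}}
\def\ch{\mathrm{ch}}
\def\Ext{\mathrm{Ext}}

\title{Hodge isometries between manifolds of $K3^{[n]}$-type of different dimensions are algebraic}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
We show that every rational Hodge isometry between the transcendental lattices of two projective irreducible symplectic manifolds, of $K3^{[n]}$-type and of $K3^{[m]}$-type, is induced by an algebraic cycle. For $n=m$ this is a theorem of Markman. We deduce the Hodge conjecture for products of such manifolds with Hodge isometric transcendental lattices, in all codimensions in the case of complex multiplication, and in codimension at most $21$ in the very general case.
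\end{abstract}

\section{Introduction}

An \emph{irreducible symplectic (IS) manifold} is a simply-connected compact K\"ahler manifold whose holomorphic 2-forms are the multiples of one symplectic form. It is \emph{of $K3^{[n]}$-type} if it is a deformation of the Hilbert scheme $S^{[n]}$ of $n$ points on a K3 surface $S$. We allow $n=1$. The second cohomology of an IS manifold $X$ carries the \emph{Beauville form} $(\cdot,\cdot)$, cf. [Bea], [Huy1]. For projective $X$, we denote by $\Ht(X)$ the orthogonal complement of the divisor classes in $H^2(X,\rat)$. We call two projective IS manifolds $X$ and $Y$ \emph{isogenous} if there is a Hodge isometry $\Ht(X)\ra\Ht(Y)$.

If $X$ is of $K3^{[n]}$-type and $n\geq 2$, then $H^2(X,\intg)$ is the orthogonal complement of a vector $v$ of square $2n-2$ in the \emph{Mukai lattice} $\Muk=E_8(-1)^{\oplus 2}\oplus U^{\oplus 4}$ ([Mar1, Ch. 9]). A primitive polarization $h$ spans with $v$ a positive definite sublattice of rank two. Let $T$ be its saturation. Apostolov proved that the isometry classes of the pairs $(T,h)$ enumerate the connected components of the moduli spaces of polarized manifolds of $K3^{[n]}$-type ([Apo]). Points of different components can have the same period. At the end of [Apo] he records a question of Markman: is the resulting Hodge isometry induced by an algebraic correspondence?

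The answer is yes. Hodge isometries between K3 surfaces are algebraic by the work of Mukai, Buskin and Huybrechts ([Muk], [Bus], [Huy2]), and Markman extended this to two manifolds of $K3^{[n]}$-type with the same $n$ ([Mar4]).

However, the period domain of the component $(T,h)$ is that of the lattice $T^{\perp}$, and it does not depend on $h$. As $h$ runs through the primitive vectors of $T$, we obtain components in infinitely many dimensions with one and the same period domain. For example, $T=\langle 2\rangle\oplus\langle 4\rangle$ gives fourfolds of degree $4$, sixfolds of degree $2$, eightfolds of degree $12$, and so on. The Hodge conjecture predicts correspondences between all these manifolds.

The aim of this paper is to construct them. We prove (Thm. 3.5) that \emph{for all $n,m\geq 1$, and all projective manifolds $X$ of $K3^{[n]}$-type and $Y$ of $K3^{[m]}$-type, every Hodge isometry $\Ht(X)\ra \Ht(Y)$ is induced by an algebraic cycle.} In Ch. 4 we apply this to the Hodge conjecture for products of isogenous manifolds.

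Some cases with $n\neq m$ were accessible before.
\begin{itemize}
\item If $X$ is isogenous to a K3 surface, the statement follows from [Mar4] by passing through Hilbert schemes. This always applies when the Picard number is at least four. It never applies to the very general point of a component with $n\geq 2$, where $\Ht(X)$ has dimension $22$.
\item For $T=A_2$ and $T=\langle 2\rangle^{\oplus 2}$, correspondences come from moduli spaces of stable objects on cubic and Gushel--Mukai fourfolds ([BLMNPS], [PPZ]).
\item O'Grady has realized the projective manifolds of $K3^{[a^2+1]}$-type as normalized components of moduli spaces of projective bundles on fourfolds ([OG]). Here the full rational Beauville forms of the two manifolds are isometric. For $n,m\geq 2$ this happens only if $(n-1)(m-1)$ is a square.
\end{itemize}

Our correspondence comes from the relative Ext complex of two universal ideal sheaves, on a product of two Hilbert schemes. The product has $42$ moduli. A theorem of Addington shows that at most $22$ equations govern the deformations of the complex, if we allow it to become twisted. Its second Chern class confines these deformations to a period domain of dimension $20$, so they fill an open subset of that domain. Every period can be moved into this subset by a rational isometry, and the theorem of Markman then applies. The idea of deforming an Ext complex as a twisted object is due to Markman, who used it on $X\times X$ by means of twistor lines ([Mar3], see also [CM], [MM]). Our dimension count is a form of semiregularity, cf. [BF].

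\section{Algebraic Correspondences}

In this section we fix notation and state the results that we use. Cohomology has rational coefficients. For a nondegenerate rational quadratic space $W$ we set
\[
\Omega_W=\{[\sigma]\in\mathbb P(W\otimes\com)\ |\ (\sigma,\sigma)=0,\ (\sigma,\overline\sigma)>0\}.
\]

Let $X$ and $Y$ be projective manifolds. A cohomology class is \emph{algebraic} if it is a rational combination of classes of subvarieties. A linear map from a subspace of $H^*(X)$ to $H^*(Y)$ is \emph{algebraic} if it has the form $x\mapsto p_{Y*}(z\cup p_X^*x)$ for an algebraic class $z$ on $X\times Y$. Linear combinations, compositions and tensor products of algebraic maps are algebraic.

For a class $z$ on $X\times Y$, let $z^{i,j}\in H^i(X)\otimes H^j(Y)$ denote its K\"unneth components. Suppose that $X$ is an IS manifold and $z^{2,j}=\sum\alpha_s\otimes\beta_s$. The \emph{contraction} of $z^{2,j}$ with $x\in H^2(X)$ is the class $\sum (x,\alpha_s)\beta_s$. Contraction in the second factor is defined in the same way.\\

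\textbf{Lemma 2.1.}
\emph{Let $X$ be a projective IS manifold, $Y$ a projective manifold, and $z\in H^{2j+2}(X\times Y)$ an algebraic class. Contraction of $z^{2,2j}$ defines an algebraic map $\Ht(X)\ra H^{2j}(Y)$. It sends divisor classes of $X$ to algebraic classes.}

\proof
Let $\dim X=2n$ and let $h$ be ample. The Fujiki relation gives a constant $c\in\rat^*$ such that $\int_X h^{2n-2}x\alpha=c\,(x,\alpha)$ for all $x\in h^{\perp}$ and $\alpha\in H^2(X)$. Hence $c^{-1}z\cup p_X^*h^{2n-2}$ induces the contraction on $\Ht(X)$.

If $x$ is a divisor class, the functional $(x,\cdot)$ is integration against a Hodge class $\gamma\in H^{4n-2}(X)$. This class is algebraic by the hard Lefschetz theorem and the theorem on $(1,1)$-classes. The contraction with $x$ is $p_{Y*}(z\cup p_X^*\gamma)$. \hfill $\blacksquare$\\

\textbf{Theorem 2.2. ([Mar4, Thm. 1.1], [CM])}
\emph{Let $X$ and $X'$ be projective manifolds of $K3^{[n]}$-type, with the same $n\geq 2$. Every Hodge isometry $\Ht(X)\ra\Ht(X')$ is algebraic. If there is such an isometry, there is also an algebraic isomorphism of graded vector spaces $H^*(X)\ra H^*(X')$.}\\

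The theorem in [Mar4] concerns Hodge isometries of $H^2$. An isometry of $\Ht$ extends to one by Witt's theorem. The isomorphism of total cohomology constructed there either preserves or reverses the grading. In the second case one composes it with the hard Lefschetz isomorphisms and their inverses, which are algebraic by [CM].

Next, let $S$ be a projective K3 surface. We identify $\Muk_\rat$ with $H^*(S)$, endowed with the Mukai pairing
\[
((r,c,s),(r',c',s'))=c\cdot c'-rs'-r's.
\]
Let $n\geq 2$, and let $\mathcal I$ be the universal ideal sheaf on $S\times S^{[n]}$. Write
\begin{equation}
\ch(\mathcal I)\sqrt{\mathrm{td}_S}=\sum_i a_i,\qquad a_i\in \Muk_\rat\otimes H^{2i}(S^{[n]}).
\end{equation}
Then $a_0=v:=(1,0,1-n)$. For $x\in\Muk_\rat$, the Mukai pairing in the first factor gives classes $(x,a_i)\in H^{2i}(S^{[n]})$.\\

\textbf{Proposition 2.3. ([Bea], [Mar2])}
\emph{The map $\theta:v^\perp\ra H^2(S^{[n]})$, $x\mapsto (x,a_1)$, is a Hodge isometry. The classes $(x,a_i)$, for $x\in\Muk_\rat$ and $i\geq 1$, generate the algebra $H^*(S^{[n]})$. In particular, the odd cohomology vanishes.}\\

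\textbf{Theorem 2.4. ([Add], see also [MM])}
\emph{Let $F:D^b(S)\ra D^b(S^{[n]})$ be the integral functor with kernel $\mathcal I$, and let $R$ be its right adjoint. The kernel of $RF$ is isomorphic to $\bigoplus_{i=0}^{n-1}\mathcal O_\Delta[-2i]$ in $D^b(S\times S)$.}\\

The kernel of $RF$ is $Rp_{13*}(p_{12}^*\mathcal I\otimes p_{32}^*\mathcal I^\vee)[2]$, where the projections are those of $S\times S^{[n]}\times S$ and all operations are derived. Replacing $\mathcal I$ by $\mathcal I^\vee$ exchanges the two copies of $S$. So the theorem also holds for the functor with kernel $\mathcal I^\vee$.

\section{Linking the components}

For a perfect complex $E$ of rank $r\neq 0$, we set, as in [Mar3],
\[
\kappa(E):=\ch(E)\exp(-c_1(E)/r).
\]
We first show that $\kappa(E)$ remains algebraic on a subset of the Kuranishi space of bounded codimension. The cohomology rings of nearby fibers are always identified by parallel transport.\\

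\textbf{Proposition 3.1.}
\emph{Let $M$ be a projective manifold with $H^0(T_M)=H^2(T_M)=0$. Let $E$ be a perfect complex on $M$ of rank $r>0$, and put $e_i:=\dim\Ext^i(E,E)-h^i(\mathcal O_M)$. Assume that $e_1=0$. Then there is an analytic subgerm $Z\subset\mathrm{Def}(M)$ of codimension at most $e_2$ such that, for all $t\in Z$, the homogeneous parts of $\kappa(E)$ are Hodge classes on $M_t$. They are algebraic whenever $M_t$ is projective.}

\proof
Represent $E$ by a bounded complex of vector bundles $(E^\bullet,d)$. For $i\neq 0$ put $\mathcal D^i=\mathcal Hom^i(E^\bullet,E^\bullet)$. Let $\mathcal D^0$ be the sheaf of differential operators of order at most one on $\bigoplus E^j$ which preserve the grading and whose symbol is a vector field times the identity. With the graded commutator and the differential $[d,\cdot]$, we obtain a sheaf $\mathcal D=\mathcal D(E)$ of differential graded Lie algebras. Its differential is $\mathcal O_M$-linear, and the functions $\mathcal O_M\subset\mathcal D^0$ form an ideal.

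Set $\mathcal A:=\mathcal D/\mathcal O_M$. The symbol gives an exact sequence of complexes of vector bundles
\[
0\ra \mathcal End^\bullet(E)/\mathcal O_M\ra\mathcal A\ra T_M\ra 0.
\]
Since $r\neq 0$, the trace splits the inclusion of $\mathcal O_M$ in $\mathcal End^\bullet(E)$. So the $i$-th hypercohomology of the left term has dimension $e_i$. The long exact sequence shows that $\mathbb H^1(\mathcal A)\ra H^1(T_M)$ is injective, and that
\begin{equation}
\dim\mathbb H^1(\mathcal A)-\dim\mathbb H^2(\mathcal A)=h^1(T_M)-e_2.
\end{equation}

The Dolbeault complex $\bigoplus A^{0,q}(M,\mathcal A^i)$ is a differential graded Lie algebra. It is elliptic, since its differential $D$ differs from $\overline\partial$ by an operator of order zero. Its bracket is a bidifferential operator of order one. Thus Kuranishi's construction applies ([Kur], cf. [GM]). Let $G$ be the Green operator and $H$ the harmonic projection. For small harmonic $t\in\mathbb H^1(\mathcal A)$, the equation
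\[
\xi=t-\tfrac12 D^*G[\xi,\xi]
\]
has a unique small solution $\xi(t)$, which is smooth and depends holomorphically on $t$. It satisfies $D\xi+\frac12[\xi,\xi]=0$ if and only if $H[\xi,\xi]=0$.

Let $K\subset\mathbb H^1(\mathcal A)$ be the reduced germ defined by the last condition. By (2), $\dim K\geq h^1(T_M)-e_2$. For $t\in K$, the symbol $\mu(t)\in A^{0,1}(T_M)$ of $\xi(t)$ is an integrable Beltrami differential. We obtain a deformation of $M$ over $K$, and its Kodaira--Spencer map is the restriction of $\mathbb H^1(\mathcal A)\ra H^1(T_M)$. As this is injective, the classifying map $K\ra\mathrm{Def}(M)$ is an embedding of germs. Let $Z$ be its image.

Now consider the complex
\[
B:=E^{\otimes r}\otimes(\det E)^{-1},\qquad \ch(B)=\kappa(E)^r.
\]
The sheaf $\mathcal D$ acts on $E^{\otimes r}$ by the Leibniz rule. It acts on $\det E$ through the natural action of $\mathcal D^0$, with the other $\mathcal D^i$ acting by zero. This respects brackets and differentials, because the graded trace of a graded commutator of $\mathcal O_M$-linear maps vanishes. A function $f$ acts on $B$ by $rf-rf=0$. Hence we get a morphism of differential graded Lie algebras $\mathcal A\ra\mathcal D(B)$ which preserves symbols.

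For $t\in K$, the operator $\overline\partial+d_B+\xi(t)$ on $A^{0,\bullet}(M,B)$ therefore has square zero. It satisfies the Leibniz rule over $(A^{0,\bullet}(M),\overline\partial+\mu(t))$. Projection of antiholomorphic tangent spaces identifies this algebra with the Dolbeault algebra of $M_t$. So the operator is a flat antiholomorphic superconnection on $M_t$.

On a compact complex manifold, such a superconnection defines a bounded complex with coherent cohomology. The Chern character of that complex equals the Chern character of the underlying graded smooth bundle, and it is represented by a sum of $(p,p)$-forms ([Blo], [BSW]). Thus $\kappa(E)^r$ is a sum of Hodge classes on $M_t$. If $M_t$ is projective, it is algebraic by GAGA. Finally, the binomial series expresses $\kappa(E)=r\,(\kappa(E)^r/r^r)^{1/r}$ as a polynomial in $\kappa(E)^r$ with rational coefficients. \hfill $\blacksquare$\\

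We now choose $M$ and $E$. Fix integers $n,k\geq 2$ and $b>0$ such that the matrix
\begin{equation}
\begin{pmatrix}2n-2& b\\ b& 2k-2\end{pmatrix}
\end{equation}
is positive definite. Then $l:=n+k-2-b$ is positive, being half the square of the vector $(1,-1)$. Let $S$ be a projective K3 surface with a line bundle $L$ of degree $2l$. The vectors
\begin{equation}
v:=(1,0,1-n),\qquad u:=e^L\cdot(1,0,1-k)=(1,L,l+1-k)
\end{equation}
have Gram matrix (3). Let $P\subset\Muk_\rat$ be the plane which they span.

Put $X_0:=S^{[n]}$ and $Y_0:=S^{[k]}$, with universal ideal sheaves $\mathcal I$ and $\mathcal J$. Put $M:=X_0\times Y_0$, let $\pi:S\times M\ra M$ be the projection, and set
\[
E:=R\pi_*(\mathcal I^\vee\otimes\mathcal J\otimes L)[1].
\]

\textbf{Lemma 3.2.}
\emph{We have $\Ext^1(E,E)=0$ and $\dim\Ext^2(E,E)=24$.}

\proof
Let $\Psi:D^b(S\times S)\ra D^b(X_0\times Y_0)$ be the functor with kernel $\mathcal I^\vee\boxtimes\mathcal J$. Then $E=\Psi(\Delta_*L)[1]$. The composition of $\Psi$ with its right adjoint has as kernel the external product of the two kernels given by Thm. 2.4. So it is the sum of the shifts $[-2i-2j]$ for $0\leq i<n$ and $0\leq j<k$. By adjunction,
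\[
\Ext^p(E,E)\cong\bigoplus_{i=0}^{n-1}\bigoplus_{j=0}^{k-1}\Ext^{p-2i-2j}_{S\times S}(\Delta_*L,\Delta_*L).
\]
The groups on the right are the Hochschild cohomology groups of $S$. They have dimensions $1,0,22,0,1$ in degrees $0,\dots,4$, and they vanish in the other degrees. For $p=1$ we get zero, and for $p=2$ we get dimension $22+1+1$. \hfill $\blacksquare$\\

To compute $\kappa(E)$, let $a_i$ be as in (1). Define $a_j'\in\Muk_\rat\otimes H^{2j}(Y_0)$ in the same way from $\mathcal J\otimes L$, so that $a_0'=u$. Multiplication by $e^L$ is a Hodge isometry of $H^*(S)$. Hence Prop. 2.3 gives Hodge isometries
\[
\theta=(\cdot,a_1):v^\perp\ra H^2(X_0),\qquad \theta'=(\cdot,a'_1):u^\perp\ra H^2(Y_0).
\]
Let $\overline a_i$ and $\overline a'_j$ be the components of
\[
\Big(\sum a_i\Big)\exp\big(-(u,a_1)/b\big)\qquad\text{and}\qquad \Big(\sum a'_j\Big)\exp\big(-(v,a'_1)/b\big).
\]
Then $(u,\overline a_1)=0$ and $(v,\overline a'_1)=0$. Moreover, $\theta=(\cdot,\overline a_1)$ on $v^\perp$ and $\theta'=(\cdot,\overline a'_1)$ on $u^\perp$. Finally, define
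\[
\psi:v^\perp\ra u^\perp,\quad x\mapsto x-\frac{(x,u)}{b}\,v,\qquad\quad
\psi':u^\perp\ra v^\perp,\quad y\mapsto y-\frac{(y,v)}{b}\,u.
\]
Both maps are bijective, because $v\notin v^\perp$ and $u\notin u^\perp$. Both restrict to the identity on $P^\perp$.\\

\textbf{Lemma 3.3.}
\emph{The complex $E$ has rank $b$, and the K\"unneth components of $\kappa:=\kappa(E)$ are $\kappa^{2i,2j}=(-1)^i(\overline a_i,\overline a'_j)$. For $x\in v^\perp$ and $y\in u^\perp$,
\begin{itemize}
\item the contraction of $\kappa^{2,2}$ with $\theta(x)$ is $-\theta'(\psi(x))$;
\item the contraction of $\kappa^{2i,2}$ with $\theta'(y)$ is $(-1)^i(\psi'(y),\overline a_i)$.
\end{itemize}}

\proof
The Grothendieck--Riemann--Roch theorem gives $\ch(E)=\sum(-1)^i(a_i,a'_j)$. In particular, the rank is $(v,u)=b$. Passing to $\overline a_i$ and $\overline a'_j$ multiplies this sum by the exponential of a class in $H^2(M)$. It also makes the part of degree two vanish, so the result is $\kappa$.

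Contracting $\overline a_1\in u^\perp\otimes H^2(X_0)$ with $\theta(x)$ gives a vector $x'\in u^\perp$. For every $z\in v^\perp$ we have $(z,x')=(\theta(z),\theta(x))=(z,x)$. Hence $x'-x\in\rat v$, which forces $x'=\psi(x)$. In the same way, contracting $\overline a'_1$ with $\theta'(y)$ gives $\psi'(y)$. The two formulas follow. \hfill $\blacksquare$\\

A point $[\sigma]\in\Omega_{\Muk_\rat}$ defines a Hodge structure of weight two on $\Muk_\rat$ whose $(2,0)$-part is $\com\sigma$. Let $V$ be the smallest rational subspace with $\sigma\in V\otimes\com$. If $V$ is nondegenerate, we denote by $q_V\in V\otimes V$ the tensor dual to its form.\\

\textbf{Proposition 3.4.}
\emph{Let $v,u\in\Muk_\rat$ be any two vectors with a positive definite Gram matrix of the form (3), where $n,k\geq 2$ and $b>0$ are integers. Let $[\sigma]\in\Omega_{\Muk_\rat}$ be orthogonal to $v$ and $u$. Then there are projective manifolds $X$ of $K3^{[n]}$-type and $Y$ of $K3^{[k]}$-type, and Hodge isometries $\theta:v^\perp\ra H^2(X)$ and $\theta':u^\perp\ra H^2(Y)$, with the following properties.
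\begin{itemize}
\item[(a)] The class $(\theta\otimes\theta')(q_V)\in H^4(X\times Y)$ is algebraic. So are the isometry $\theta'\theta^{-1}:\Ht(X)\ra\Ht(Y)$ and its inverse.
\item[(b)] The algebra $H^*(X)$ is generated by algebraic classes and by the images of algebraic maps $\Ht(X)\ra H^{2i}(X)$ with $i\geq 1$.
\end{itemize}}

\proof
The statement does not change if we apply an element of $O(\Muk_\rat)$ to $(v,u,\sigma)$. By Witt's theorem we may assume that $v$ and $u$ are the vectors (4). The group $O(P^\perp\otimes\rea)$ acts transitively on $\Omega_{P^\perp}$. Its subgroup $O(P^\perp)$ of rational isometries is dense, since every real isometry is a product of reflections, and reflections can be approximated by rational ones. So every $O(P^\perp)$-orbit in $\Omega_{P^\perp}$ is dense. It therefore suffices to prove the statement for all $[\sigma]$ in a neighborhood of the period of $S$.

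We apply Prop. 3.1 to $M=X_0\times Y_0$ and $E$. We have $T_M\cong\Omega^1_M$, and $M$ has no odd cohomology. Thus $H^0(T_M)=H^2(T_M)=0$. Moreover, $\mathrm{Def}(M)=\mathrm{Def}(X_0)\times\mathrm{Def}(Y_0)$ is smooth of dimension $42$. Since $h^2(\mathcal O_M)=2$, Lemma 3.2 gives $e_1=0$ and $e_2=22$. We obtain a germ $Z$ with $\dim Z\geq 20$.

By the local Torelli theorem, the markings $\theta$ and $\theta'$ identify $\mathrm{Def}(M)$ with the germ of $\Omega_{v^\perp}\times\Omega_{u^\perp}$ at a point. Let $([\sigma],[\sigma'])$ lie in $Z$. There $\kappa^{2,2}$ is a Hodge class, so $\psi$ is a morphism of Hodge structures by Lemma 3.3. Hence $\psi(\sigma)$ is a nonzero multiple of $\sigma'$, and
\[
0=(\psi(\sigma),\psi(\sigma))=\frac{2n-2}{b^2}\,(\sigma,u)^2.
\]
It follows that $[\sigma]\in\Omega_{P^\perp}$ and $[\sigma']=[\psi(\sigma)]=[\sigma]$. So $Z$ is contained in the diagonal copy of $\Omega_{P^\perp}$, which is smooth of dimension $20$. As $\dim Z\geq 20$, the two germs coincide.

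Let $X\times Y$ be the fiber over a point $[\sigma]$ of this germ. The lines $P\cap v^\perp$ and $P\cap u^\perp$ give rational $(1,1)$-classes of positive square on $X$ and on $Y$. Both manifolds are therefore projective ([Huy1, Thm. 3.11] and its erratum). Hence $\kappa$ is algebraic on $X\times Y$. Note that $\theta(V)=\Ht(X)$ and $\theta'(V)=\Ht(Y)$.

The components $\kappa^{2i,0}$ and $\kappa^{0,2j}$ are algebraic, as we see by restricting to the fibers of the two projections. Hence $\kappa^{2,2}$ is algebraic. The map $\psi$ is the identity on $V\subset P^\perp$, and it sends divisor classes to divisor classes. So $\kappa^{2,2}+(\theta\otimes\theta')(q_V)$ is a sum of external products of divisor classes. This proves the first assertion of (a). The second follows from Lemma 2.1, applied to each factor.

For (b), note that the classes $(x,\overline a_1)$ span $H^2(X)$. Hence the classes $(x,\overline a_i)$ generate the same algebra as the classes $(x,a_i)$, namely $H^*(X)$. Since $b\neq 0$, we have $\Muk_\rat=\rat u\oplus v^\perp=\rat u\oplus\psi'(u^\perp)$. The classes $(u,\overline a_i)=(-1)^i\kappa^{2i,0}$ are algebraic. The classes $(\psi'(y),\overline a_i)$ are, up to sign, the contractions of $\kappa^{2i,2}$ with the classes of $H^2(Y)$. By Lemma 2.1, they are spanned by algebraic classes and the image of an algebraic map $\Ht(Y)\ra H^{2i}(X)$. By (a), we may replace $\Ht(Y)$ with $\Ht(X)$. \hfill $\blacksquare$\\

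For fixed $n$ and $k$ there are only finitely many matrices (3). To link two arbitrary isogenous manifolds, we therefore pass through an auxiliary dimension.\\

\textbf{Theorem 3.5.}
\emph{Let $X$ and $Y$ be projective manifolds of $K3^{[n]}$-type and $K3^{[m]}$-type, with $n,m\geq 1$. Every Hodge isometry $\varphi:\Ht(X)\ra\Ht(Y)$ is algebraic.}

\proof
For a K3 surface $S$, the natural Hodge isometry $\Ht(S)\ra\Ht(S^{[2]})$ and its inverse are algebraic, by Lemma 2.1 applied to the universal subscheme. So we may assume that $n,m\geq 2$.

Identify $H^2(X)$ with $v^\perp\subset\Muk_\rat$, where $(v,v)=2n-2$. Let $\sigma$ span $H^{2,0}(X)$ and put $V:=\Ht(X)$. The space $N:=V^\perp\subset\Muk_\rat$ contains $v$ and has signature $(2,s)$ for some $s\geq 0$. By Witt's theorem, we may identify $H^2(Y)$ with $w^\perp\subset\Muk_\rat$, where $w\in N$ and $(w,w)=2m-2$, in such a way that $\varphi$ becomes the identity of $V$.

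We may assume that $v$ and $w$ span a positive definite plane. Indeed, choose $w'\in N\otimes\rea$ of square $2m-2$ which spans such a plane with $v$. The vectors $w-w'$ and $w+w'$ cannot both be isotropic. After changing the sign of $w'$, we may assume that $w-w'$ is not. The reflection in $w-w'$ maps $w$ to $w'$. We compose the identification of $H^2(Y)$ with the reflection in a rational vector of $N$ close to $w-w'$. This reflection is the identity on $V$, and it moves $w$ close to $w'$.

Now choose a rational vector $u$ in the plane $\langle v,w\rangle$ which is neither proportional nor orthogonal to $v$ or to $w$. Replace $u$ by a multiple, and change the signs of $v$ and $w$ if necessary. Then $(u,v)$ and $(u,w)$ are positive integers, and $(u,u)=2k-2$ for an integer $k\geq 2$.

Apply Prop. 3.4 to $(v,u,\sigma)$ and to $(w,u,\sigma)$. We obtain a pair $(X',W_1)$ of types $K3^{[n]}$ and $K3^{[k]}$, and a pair $(Y',W_2)$ of types $K3^{[m]}$ and $K3^{[k]}$. The transcendental spaces of all four manifolds are identified with $V$. Thus $\varphi$ is the composition of the Hodge isometries
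\[
\Ht(X)\ra\Ht(X')\ra\Ht(W_1)\ra\Ht(W_2)\ra\Ht(Y')\ra\Ht(Y)
\]
given by the identity of $V$. The second and fourth arrows are algebraic by Prop. 3.4(a). The other three join manifolds of equal dimension, so they are algebraic by Thm. 2.2. \hfill $\blacksquare$\\

In the language of [Apo], we obtain:\\

\textbf{Corollary 3.6.}
\emph{Let $T$ be an even positive definite lattice of rank two, and let $h_1,h_2\in T$ be any two primitive vectors. Let $(X_1,H_1)$ and $(X_2,H_2)$ be points of the components given by $(T,h_1)$ and $(T,h_2)$ which have the same period. Then the resulting Hodge isometry between their primitive second cohomology groups is algebraic.}

\proof
The isometry is algebraic on the transcendental part by Thm. 3.5. On divisor classes, any linear map to divisor classes is induced by external products of curve classes and divisor classes. These products act by zero on the transcendental part, so we can use them to correct the cycle. \hfill $\blacksquare$

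\section{Hodge classes on products}

In this section we apply Thm. 3.5 to the Hodge conjecture and give examples. Let $X_1,\dots,X_s$ be pairwise isogenous projective manifolds, with $X_i$ of $K3^{[n_i]}$-type. Repetitions are allowed. Put
\[
W:=X_1\times\dots\times X_s,\qquad V:=\Ht(X_1),
\]
and regard $V^{\otimes a}$ as a subspace of $H^{2a}(X_1^a)$.\\

\textbf{Proposition 4.1.}
\emph{The space $H^{2p}(W)$ is spanned by the images of algebraic maps $V^{\otimes a}\ra H^{2p}(W)$ with $0\leq a\leq p$.}

\proof
By the K\"unneth formula and Thm. 3.5, it suffices to treat one factor $X$, with $V=\Ht(X)$. For a K3 surface the claim is clear. Otherwise let $v$, $\sigma$ and $N$ be as in the proof of Thm. 3.5. Choose $u\in N$ which spans a positive definite plane with $v$ and satisfies $(u,v)>0$. After replacing $u$ by a multiple, we can apply Prop. 3.4. It gives a manifold $X'$ of the same dimension as $X$ and isogenous to it.

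By Prop. 3.4(b), $H^{2p}(X')$ is spanned by the images of maps
\[
x_1\otimes\dots\otimes x_a\mapsto\gamma\cup f_1(x_1)\cup\dots\cup f_a(x_a),
\]
where the class $\gamma$ and the maps $f_j$ are algebraic. Each $f_j$ takes values in degree at least two, so $a\leq p$. These maps are algebraic, because cup product is pull-back to the diagonal. Thm. 2.2 transfers the claim from $X'$ to $X$. \hfill $\blacksquare$\\

Let $K$ be the algebra of Hodge endomorphisms of $V$. By Zarhin's theorem ([Zar]), $K$ is a totally real field or a CM field. If $K=\rat$, the Hodge group of $V$ is $SO(V)$. If $K$ is a CM field, it is the group of all $K$-linear isometries of $V$.\\

\textbf{Theorem 4.2.}
\emph{The Hodge conjecture holds for $W$ in each of the following cases:
\begin{itemize}
\item in all codimensions, if it holds for all powers of $X_1$;
\item in all codimensions, if $K$ is a CM field;
\item in codimension $p<\dim V$, if $K=\rat$;
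\item in all codimensions, if $K=\rat$ and $n_1+\dots+n_s<\dim V$.
\end{itemize}}

\proof
The maps in Prop. 4.1 are morphisms of polarizable Hodge structures, up to Tate twist. By semisimplicity, every Hodge class in $H^{2p}(W)$ is a sum of images of Hodge classes in the spaces $V^{\otimes a}$ with $a\leq p$. It suffices to show that these are algebraic. In the first case this is the hypothesis.

For the other cases we use the invariant theory that is known from powers of K3 surfaces (cf. [RM]). The class $q_V$ is algebraic on $X_1\times X_1$, by Prop. 3.4(a) and Thm. 3.5.

Let $K$ be a CM field. Over $\com$, the Hodge group is a product of general linear groups, and $V$ is the sum of their standard representations and the duals of these. So its invariants in $V^{\otimes a}$ are spanned by permutations of tensor products of invariants in $V\otimes V$. The latter are the classes $(e\otimes 1)(q_V)$ with $e\in K$. It remains to show that every $e\in K$ is algebraic.

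The elements with $e\overline e=1$ are Hodge isometries, hence algebraic. Their rational span is a subfield of $K$. For every $x$ with $\overline x=-x$, this subfield contains $(1+x)/(1-x)$, and therefore $x$. Such elements $x$ generate $K$, which proves the second case.

Let $K=\rat$. For $a<\dim V$, the invariants of $SO(V)$ in $V^{\otimes a}$ are spanned by permutations of tensor powers of $q_V$. This proves the third case. By the hard Lefschetz theorem, the Hodge conjecture for $W$ reduces to codimensions $p\leq n_1+\dots+n_s$. This proves the fourth. \hfill $\blacksquare$\\

\textbf{Remarks.}

(1) \textbf{Example:} Let $(X,H)$ be a very general point of a component $(T,h)$ of dimension $2n\geq 4$ and degree $2d$. Then $V=T^\perp\otimes\rat$ has dimension $22$, and $K=\rat$. By Witt's theorem and the surjectivity of the period map, $X$ is isogenous to a manifold of $K3^{[m]}$-type if and only if $m\geq 2$ and
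\[
m-1=(n-1)x^2+dy^2
\]
has a rational solution. By Thm. 4.2, the Hodge conjecture holds in codimension at most $21$ on every product of manifolds isogenous to $X$ in this series.

For instance, the Debarre--Voisin fourfolds ([DV]) have degree $22$ and divisibility $2$, so $T$ has Gram matrix $\left(\begin{smallmatrix}2&1\\1&6\end{smallmatrix}\right)$. This lattice has primitive vectors of squares $6$, $10$ and $22$. So a very general such fourfold has the same period as an eightfold of degree $66$, a twelvefold of degree $110$, and a manifold of dimension $24$ and degree $2$. The Hodge conjecture holds in all codimensions for the product of any two distinct manifolds among these four.

(2) By Thm. 3.5, the algebraicity of the Kuga--Satake correspondence for a manifold of $K3^{[n]}$-type depends only on its isogeny class, and not on $n$. By Thm. 4.2, the same is true of the Hodge conjecture for all its powers.

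(3) We do not prove the Hodge conjecture for all products of manifolds of $K3^{[n]}$-type. Our correspondences are rational combinations of isometries on the transcendental parts. They do not give real multiplication or general Hodge similarities. Nor do they give the determinant in $\bigwedge^{\dim V}V$, which is the reason for the bound on the codimension in Thm. 4.2.

\section*{References}
{\small
\begin{description}
\item[{[Add]}] N. Addington, \emph{New derived symmetries of some hyperk\"ahler varieties}, Algebr. Geom. 3 (2016).
\item[{[Apo]}] A. Apostolov, \emph{Moduli spaces of polarized irreducible symplectic manifolds are not necessarily connected}, Ann. Inst. Fourier 64 (2014).
\item[{[BLMNPS]}] A. Bayer, M. Lahoz, E. Macr\`i, H. Nuer, A. Perry, P. Stellari, \emph{Stability conditions in families}, Publ. Math. IH\'ES 133 (2021).
\item[{[Bea]}] A. Beauville, \emph{Vari\'et\'es k\"ahl\'eriennes dont la premi\`ere classe de Chern est nulle}, J. Differential Geom. 18 (1983).
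\item[{[BSW]}] J.-M. Bismut, S. Shen, Z. Wei, \emph{Coherent sheaves, superconnections, and Riemann--Roch--Grothendieck}, Progr. Math. 347, Birkh\"auser, 2023.
\item[{[Blo]}] J. Block, \emph{Duality and equivalence of module categories in noncommutative geometry}, CRM Proc. Lecture Notes 50 (2010).
\item[{[BF]}] R.-O. Buchweitz, H. Flenner, \emph{A semiregularity map for modules and applications to deformations}, Compos. Math. 137 (2003).
\item[{[Bus]}] N. Buskin, \emph{Every rational Hodge isometry between two K3 surfaces is algebraic}, J. Reine Angew. Math. 755 (2019).
\item[{[CM]}] F. Charles, E. Markman, \emph{The standard conjectures for holomorphic symplectic varieties deformation equivalent to Hilbert schemes of K3 surfaces}, Compos. Math. 149 (2013).
\item[{[DV]}] O. Debarre, C. Voisin, \emph{Hyper-K\"ahler fourfolds and Grassmann geometry}, J. Reine Angew. Math. 649 (2010).
\item[{[GM]}] W. Goldman, J. Millson, \emph{The homotopy invariance of the Kuranishi space}, Illinois J. Math. 34 (1990).
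\item[{[Huy1]}] D. Huybrechts, \emph{Compact hyperk\"ahler manifolds: basic results}, Invent. Math. 135 (1999); erratum, ibid. 152 (2003).
\item[{[Huy2]}] D. Huybrechts, \emph{Motives of isogenous K3 surfaces}, Comment. Math. Helv. 94 (2019).
\item[{[Kur]}] M. Kuranishi, \emph{New proof for the existence of locally complete families of complex structures}, Proc. Conf. Complex Analysis (Minneapolis), Springer, 1965.
\item[{[Mar1]}] E. Markman, \emph{A survey of Torelli and monodromy results for holomorphic-symplectic varieties}, Springer Proc. Math. 8 (2011).
\item[{[Mar2]}] E. Markman, \emph{Generators of the cohomology ring of moduli spaces of sheaves on symplectic surfaces}, J. Reine Angew. Math. 544 (2002).
\item[{[Mar3]}] E. Markman, \emph{The Beauville--Bogomolov class as a characteristic class}, J. Algebraic Geom. 29 (2020).
\item[{[Mar4]}] E. Markman, \emph{Rational Hodge isometries of hyper-K\"ahler varieties of $K3^{[n]}$-type are algebraic}, Compos. Math. 160 (2024).
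\item[{[MM]}] E. Markman, S. Mehrotra, \emph{Integral transforms and deformations of K3 surfaces}, arXiv:1507.03108.
\item[{[Muk]}] S. Mukai, \emph{On the moduli space of bundles on K3 surfaces I}, in: Vector bundles on algebraic varieties, Tata Institute, 1987.
\item[{[OG]}] K. O'Grady, \emph{HK manifolds of Type $K3^{[a^2+1]}$ as moduli spaces of projective bundles on HK manifolds of Type $K3^{[2]}$}, arXiv:2606.03775.
\item[{[PPZ]}] A. Perry, L. Pertusi, X. Zhao, \emph{Stability conditions and moduli spaces for Kuznetsov components of Gushel--Mukai varieties}, Geom. Topol. 26 (2022).
\item[{[RM]}] J. Ram\'on Mar\'i, \emph{On the Hodge conjecture for products of certain surfaces}, Collect. Math. 59 (2008).
\item[{[Zar]}] Yu. Zarhin, \emph{Hodge groups of K3 surfaces}, J. Reine Angew. Math. 341 (1983).
\end{description}}

\end{document}
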